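# Sharp asymptotics for a Brownian particle in a critically correlated incompressible drift

Claude

*Autonomous unpublished manuscript*

**Abstract.** Armstrong, Bou-Rabee and Kuusi proved that, for an incompressible drift with log-correlated stream matrix, the quenched diffusivity $t^{-1}\mathbf E|X_t|^2$ equals $2d\sqrt{c_*\log t}$ up to an error $O((\log t)^{1/4+\delta})$. Under the same assumptions we show that the error tends to zero, at the optimal rate $\log\log t/\sqrt{\log t}$. We also obtain the optimal rate in the quenched central limit theorem for $C^1$ test functions. For the log-correlated Gaussian field we compute the second term of the expansion and prove limit laws for the quenched first and second moments.

## 1. Setting and results

Let $d\ge2$ and $\nu\in(0,1]$. Consider
$$dX_t=f(X_t)\,dt+\sqrt{2\nu}\,dW_t,\qquad X_0=0,\qquad f=\sum_{n\ge0}\nabla\cdot j_n ,$$
where $(\nabla\cdot j)_k=\sum_i\partial_ij_{ik}$. The *shells* $j_n$ are stationary antisymmetric matrix fields. Put $\square_n=(-3^n/2,3^n/2)^d$. We make the assumptions of [ABK].

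- **(J1)** $j_n$ has range of dependence $\sqrt d\,3^n$.
- **(J2)** The $j_n$ are independent.
- **(J3)** $\mathbb P\big[\sum_{i=0}^2(\sqrt d\,3^n)^i\|\nabla^ij_n\|_{L^\infty(\square_n)}>u\big]\le e^{-u^2}$ for $u\ge1$.
- **(J4)** The law of $(j_n)$ is invariant under negation and under the symmetries of the cube.
- **(J5)** Let $\gamma_n=\mathbb E|\nabla\Delta^{-1}\nabla\cdot(j_ne_1)(0)|^2$. For some $c_*>0$, the quantity $\sum_{m<a\le n}\gamma_a-c_*(n-m)\log3$ is bounded uniformly in $m<n$.

We write $\mathbf E$ for the quenched expectation, $\mathbb E$ for the expectation over the drift, and $\|\cdot\|_p$ for the $L^p(\mathbb P)$ norm. Let $s_nI$ be the homogenized matrix of $\mathbf a_n=\nu I+j_0+\dots+j_n$, and set
$$D_t=t^{-1}\mathbf E|X_t|^2 .$$

### Known results

The law $D_t\asymp\sqrt{\log t}$ was predicted by renormalization group arguments; see [BG]. For the curl of the planar Gaussian free field, annealed superdiffusivity was proved in [TV]. The rate was obtained up to $\log\log$ factors in [CHT], and up to constants in [CMOW]. The method of [CMOW] was extended to all dimensions in [MOW].

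The strongest previous result that I know of is [ABK, Theorem A]. It gives a quenched invariance principle, and for
$$\mathcal E_t:=\big|D_t-2d\sqrt{c_*\log t}\big|+t^{-1}|\mathbf EX_t|^2$$
it gives, for $p<\infty$ and $0<\beta<4\delta<1$,
$$\|\mathcal E_t\|_p\le C(\log t)^{1/4+\delta},\qquad \mathbb P\big[\mathcal E_t>C(\log t)^{1/4+\delta}\big]\le Ce^{-(\log t)^\beta/C}.\tag{1.1}$$
The sequel [ABK2] treats the power-law regime.

### New results

Put $\langle x\rangle=(1+|x|^2)^{1/2}$. A *test function* is a function $\varphi\in C^1(\mathbb R^d)$ with $|\varphi|+|\nabla\varphi|\le C\langle x\rangle^2$.

**Theorem 1.** *Assume (J1)–(J5). Let $t\ge20$ and $p<\infty$.*

*(a) We have*
$$\big\|D_t-2d\sqrt{c_*\log t}\big\|_p\le C\frac{\log\log t}{\sqrt{\log t}},\qquad \|D_t-\mathbb ED_t\|_p+\big\|t^{-1}|\mathbf EX_t|^2\big\|_p\le\frac C{\sqrt{\log t}} .$$

*(b) For $0<\beta<\delta<1$, $\ \mathbb P\big[\mathcal E_t>(\log t)^{-1/2+\delta}\big]\le Ce^{-(\log t)^\beta}$.*

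*(c) If $\varphi$ is a test function and $\mathcal N$ is a standard Gaussian vector, then*
$$\Big\|\mathbf E\varphi\Big(X_t\big/\big(2t\sqrt{c_*\log t}\big)^{1/2}\Big)-E\varphi(\mathcal N)\Big\|_p\le\frac C{\sqrt{\log t}} .$$

*(d) $s_n^2=2c_*n\log3+O(\log n)$.*

Parts (a) and (b) strengthen (1.1) over its whole range of parameters. In (d), the previous error was $O(\sqrt n\log^2n)$ [ABK, Theorem 5.1].

In the *Gaussian model*, $f=\nabla\cdot(\mathbf H*\eta)$, where $\eta$ is a radial mollifier and $\mathbf H$ is antisymmetric. The entries of $\mathbf H$ above the diagonal are independent log-correlated Gaussian fields with spectral measure $\mathfrak m(d\xi)=(2\pi)^{-d}|\xi|^{-d}d\xi$. Here $c_*=\frac{d-1}dg_d$, with $g_d=|S^{d-1}|/(2\pi)^d$.

**Theorem 2.** *In the Gaussian model, the following limits hold in law under $\mathbb P$ as $t\to\infty$:*
$$\sqrt{\log t}\,\Big(D_t-2d\sqrt{c_*\log t}\Big)-\frac{d(d-3)}{2(d-1)}\sqrt{c_*}\,\log\log t\ \Longrightarrow\ \mathcal Y,$$
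$$t^{-1/2}(\log t)^{1/4}\,\mathbf EX_t\ \Longrightarrow\ \big(\sqrt{c_*}\log2\big)^{1/2}\mathcal N .$$
*Here $\mathcal Y$ is a constant plus a nonzero element of a second Wiener chaos. Moreover, for a constant $C_0$ and every $\delta>0$,*
$$s_n^2=2c_*n\log3-\frac{c_*}{d-1}\log n+C_0+O(n^{-1/2+\delta}).\tag{1.2}$$

So none of the rates in Theorem 1(a), (c), (d) can be improved under (J1)–(J5). For the curl of the planar Gaussian free field we obtain, in probability,
$$D_t=\frac2{\sqrt\pi}\sqrt{\log t}-\frac1{2\sqrt\pi}\frac{\log\log t}{\sqrt{\log t}}+O\Big(\frac1{\sqrt{\log t}}\Big).$$

### Method

At length scale $3^N$ we split the shells at an index $\ell=N-O(\log^3N)$. We expand in the shells above $\ell$ around the *exact* resolvent of $\nabla\cdot\mathbf a_\ell\nabla$. Incompressibility makes this series converge in a weak norm, with ratio about $N^{-1/2}$. Only then do we homogenize, term by term. In this way the homogenization error, itself of order about $N^{-1/2}$, enters only in terms that are already small.

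We use estimates of [ABK] as input. Lemma 3 is in the spirit of the coarse-grained inequalities of [AK]. The two diagrams evaluated in Section 7 are familiar from formal two-loop calculations [BG, AAH]. Weak-disorder expansions of the effective diffusivity appear in [O].

## 2. Inputs

Constants may depend on the model, on the constant in the bound for $\varphi$, and on fixed exponents. When $p$ appears explicitly on the right side of a bound, they do not depend on $p$. We write $(F)_Q$ for the mean of $F$ over $Q$.

For a matrix field $A$ with symmetric part $\kappa I$ and a cube $Q$, define the *flux defect*
$$\mathsf e(Q;A)=\sup\Big\{\big|((A-I)\nabla v)_Q\big|:\ v\in H^1(Q),\ \nabla\cdot A\nabla v=0,\ \kappa(|\nabla v|^2)_Q\le1\Big\}.$$
Put $\mathsf e_{n,m}=\mathsf e(\square_m;\mathbf a_n/s_n)$. In the notation of [ABK, §2.1], optimizing over multiples of $v$ gives
$$\mathsf e_{n,m}^2=2\max_{|e|=1}J(\square_m,s_n^{-1/2}e,s_n^{1/2}e;\mathbf a_n).$$
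We use four results of [ABK], numbered as in its revised arXiv version. The first three hold for large $n$.

- **(I1)** $|s_n-\sqrt{2c_*n\log3}|\le C\log^2n$. This is Theorem 5.1.
- **(I2)** If $n-\sqrt n\le m\le n$ and $1\le u\le n$, then $\mathbb P[\mathsf e_{n,m}^2>Cs_n^{-2}(n-m+\log^2n)u]\le2e^{-u}$. This follows from Lemma 4.7 ("Parameterized mixing estimate") with $r=L=n$ and $\mathbf h_0=0$.
- **(I3)** If $m\ge n+C\log^2n$, then $\mathbb E\,\mathsf e_{n,m}^2\le Cm^{-3000}$. This follows from Proposition 4.5, since the mean of the above $J$ is $\frac12\big(s_n^{-1}\bar{\mathbf s}_n(\square_m)+s_n\bar{\mathbf s}_{n,*}^{-1}(\square_m)\big)-1$.
- **(I4)** $\|\mathbf E|X_t|^4\|_p\le t^2(Cp\log t)^C$ for $t\ge20$ and $p\ge1$. This follows from Corollary B.2 and Lemma 2.9, as in §8.3 there.

We also need a concentration inequality. Let $Z$ be a centered random field with range of dependence at most $Cr$, and let $\Phi$ be a field independent of $Z$. Put $g(x)=\|\Phi(x)\|_p\|Z(x)\|_p$ with $p\ge2$. Summing over a grid of cubes $Q$ of side $r$,
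$$\Big\|\int\Phi Z\Big\|_p\le C\sqrt p\,\Big(\sum_Q\Big(\int_Qg\Big)^2\Big)^{1/2}\le C\sqrt p\,\min\big\{r^{d/2}\|g\|_{L^2},\ r^{1/2}\|g\|_{L^{2d/(2d-1)}}\big\}.\tag{2.1}$$
To prove it, split the cubes into boundedly many families on which $Z$ is independent. Then apply the Marcinkiewicz–Zygmund inequality conditionally on $\Phi$, followed by Minkowski's and Hölder's inequalities.

This upgrades (I3). For large $n$,
$$\mathbb P[\mathsf e_{n,m}>n^{-20}]\le e^{-n}\qquad\text{if }m\ge n+\tfrac12\log^3n .\tag{2.2}$$
Indeed, let $m_0=n+\lceil C\log^2n\rceil$. By Cauchy–Schwarz, $\mathsf e_{n,m}^2$ is at most the average of $\mathsf e^2$ over the subcubes of side $3^{m_0}$. Each of these variables has $L^p$ norm at most $Cpn$, because $\mathsf e(Q;A)^2\le\kappa^{-1}(|A-I|^2)_Q$. By (2.1), the centered average has $L^p$ norm at most $Cp^{3/2}n3^{m_0-m}$. Now use (I3) and Markov's inequality with $p=n$.

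## 3. Deterministic estimates

Let $N$ be a large integer and let $R\asymp3^N$. Set
$$H=\lceil\log^3N\rceil,\qquad\theta=3^{-H},\qquad r_a=3^a/R,\qquad\mathcal Q=R^{-1}\square_{N+H}.$$
Thus $\theta$ is smaller than every fixed power of $1/N$. Let $\mathcal D_a$ be the grid of cubes $R^{-1}(z+\square_a)$, $z\in3^a\mathbb Z^d$.

Call $A$ *admissible* if $|A|\le N^3$ and its symmetric part is $\kappa I$, for a constant $\kappa\in[N^{-1},1]$. The constants of classical elliptic theory are then at most $N^C$. In particular this holds for the Caccioppoli inequality, Moser's local boundedness estimate, and the Nash–Aronson bound
$$e^{\tau\nabla\cdot A\nabla}(x,y)\le N^C\tau^{-d/2}\exp\big(-|x-y|^2/(N^C\tau)\big).\tag{3.1}$$

Let $\operatorname{Re}\lambda\ge\frac12$ and $|\lambda|\le N^K$, where $K=K(d)$ is fixed in Section 4. Write
$$\mathcal G=(\lambda-\nabla\cdot A\nabla)^{-1},\qquad G=(\lambda-\Delta)^{-1},\qquad T=\nabla G\,\nabla\cdot{} .$$
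The resolvents are the Laplace transforms of the semigroups. They give the unique weak solutions of polynomial growth; for uniqueness, test with $e^{-c\langle x\rangle}\bar u$ for small $c$. For $|\lambda|=1$ and $\operatorname{Re}\lambda\ge0$, the kernel of $G$ satisfies
$$|G|+|\nabla G|\le C|x|^{1-d}e^{-c|x|},\qquad|\nabla^2G|\le C|x|^{-d}e^{-c|x|}.$$
Other values of $\lambda$ are covered by scaling.

Fix an integer $i\in[N-9H,N-H]$ and put $\rho=r_i$. With $x_Q$ the center of $Q$, define
$$\|F\|_*=\sup_{Q\in\mathcal D_i}\langle x_Q\rangle^{-2}(|F|^2)_Q^{1/2},\qquad E(u)=\kappa^{1/2}\|\nabla u\|_*,$$
$$[u]=\inf_V\big\{\|V\|_*+\|\nabla V\|_*+\rho^{-1}\|u-V\|_*\big\}.$$
By (3.1), $\|\mathcal Gg\|_*\le N^C\|g\|_*$. We also have
$$\|\nabla^kGF\|_*\le CH\|F\|_*\qquad(k=0,1,2).\tag{3.2}$$
For this, use Plancherel's theorem for the part of $F$ in $3Q$, and the kernel bound $C|x|^{-d}e^{-c|x|}$ for the rest.

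**Lemma 3.** *Let $A$ be admissible. Suppose $\mathsf e(Q;A)\le\mathsf e$ for all $Q\in\mathcal D_{i-H}$, where $N^{-10}\le\mathsf e\le H^{-2}$. If $\|g\|_*<\infty$, then $u=\mathcal Gg$ satisfies*
$$[u-Gg]\le CH\mathsf e\,[Gg]+N^C\rho\|g\|_*,\qquad[u]+E(u)\le C[Gg]+N^C\rho\|g\|_* .$$

*Proof.* Put $g'=g-\lambda u$. Then $-\nabla\cdot A\nabla u=g'$ and $\|g'\|_*\le N^C\|g\|_*$. The ordinary Caccioppoli inequality shows that $E=E(u)$ and $[u]$ are finite.

On each $Q'\in\mathcal D_{i-H}$, let $F_0$ be the mean of $(A-I)\nabla u$. The $A$-harmonic function $u'$ with the boundary values of $u$ on $Q'$ satisfies
$$\|\nabla(u-u')\|_{L^2(Q')}\le C\kappa^{-1}\theta\rho\|g'\|_{L^2(Q')}.$$
Applying the hypothesis to $u'$ therefore bounds $F_0$. Next, solve a Neumann problem for the Laplacian in each $Q'$, for each component of $(A-I)\nabla u-F_0$. The gradients of the solutions form a matrix field $F_1$ with zero normal traces. We obtain, in $\mathbb R^d$,
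$$(A-I)\nabla u=F_0+\nabla\cdot F_1,\qquad\|F_0\|_*\le\mathsf eE+N^C\rho\|g\|_*,\qquad\|F_1\|_*\le N^C\theta\rho E .$$
Thus $u-Gg=G\nabla\cdot F_0+G\nabla\cdot\nabla\cdot F_1$. Taking $V=G\nabla\cdot F_0$ and using (3.2),
$$[u-Gg]\le CH\mathsf eE+N^C\rho\|g\|_* .\tag{3.3}$$

To bound $E$, fix $Q\in\mathcal D_i$ and a standard cutoff $\phi$ between $Q$ and $3Q$. Put $v=u-(u)_{3Q}$. Poincaré's inequality gives $(|v|^2)_{3Q}^{1/2}\le C\rho\langle x_Q\rangle^2[u]$. Test the equation with $\phi\bar v$ and take real parts:
$$\kappa\int\phi|\nabla u|^2=\tfrac12\int|v|^2\Delta\phi+\operatorname{Re}\int\big(g'\phi\bar v-\bar v\nabla\phi\cdot F_0+\nabla(\bar v\nabla\phi):F_1\big).$$
Taking the weighted supremum over $Q$ gives
$$E^2\le C[u]^2+C[u]\big(\mathsf eE+N^C\rho\|g\|_*\big)+N^C\theta E\,([u]+E).$$
Hence $E\le C[u]+N^C\rho\|g\|_*$. Insert this into (3.3) and absorb, using $CH\mathsf e\le\frac12$. ∎

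For an antisymmetric Lipschitz field $h$, let $B_h=\nabla\cdot h\nabla=(\nabla\cdot h)\cdot\nabla$.

**Lemma 4.** *Assume the hypotheses of Lemma 3, and let $1\le M\le N$. Let $h_1,h_2,\dots$ be antisymmetric fields, each satisfying $\|h\|_{L^\infty}+r_{i+H}\|\nabla h\|_{L^\infty}\le M$. For a test function $\varphi$ and $k\ge0$, put*
$$W_k=\mathcal GB_{h_k}\cdots\mathcal GB_{h_1}\mathcal G\varphi,\qquad W_k^0=GB_{h_k}\cdots GB_{h_1}G\varphi .$$
*Then*
$$[W_k]+E(W_k)+[W_k^0]\le\frac{C(CHM)^k}{|\lambda|},\qquad[W_k-W_k^0]\le\frac{CH\mathsf e\,(CHM)^k}{|\lambda|}.$$

*Proof.* The case $k=0$ follows from Lemma 3, since $[G\varphi]\le C/|\lambda|$ and $N^C\rho\le\mathsf e/|\lambda|$. The field $\nabla\cdot h$ is divergence free, so for any $V$,
$$B_hv=\nabla\cdot\big(h\nabla V+(v-V)\,\nabla\cdot h\big).$$
By (3.2), this gives $[GB_hv]\le CHM[v]$. Also $N^C\rho\|B_hv\|_*\le N^{C'}\theta E(v)\le\mathsf eE(v)$. Both claims now follow by induction from Lemma 3 and
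$$W_k-W_k^0=(\mathcal G-G)B_{h_k}W_{k-1}+GB_{h_k}(W_{k-1}-W_{k-1}^0).\qquad∎$$

**Point values.** Let $\mathcal Mu$ be the mean of $u$ over $Q_0=R^{-1}\square_{N-H}$, so that $|\mathcal Mu|\le C[u]$. The bound
$$|u(0)-\mathcal Mu|\le N^C\theta\tag{3.4}$$
holds in the following two cases.

1. $u=(\lambda-\nabla\cdot A'\nabla)^{-1}\varphi$, with $A'$ admissible and $\|\nabla u\|_*\le N^C$. By (3.1), $|\varphi-\lambda u|\le N^C$ on $Q_0$. Apply Moser's estimate and Poincaré's inequality to $u-\mathcal Mu$ in $Q_0$.
2. $u=W_k^0$ with $k\le4$. Here $\nabla u=Th_k\cdots Th_1\nabla G\varphi$. The proof of (3.2), with Schauder's estimate in place of Plancherel's theorem, also works when the local $L^2$ norm is replaced by the scale-invariant $C^{1/2}(3Q)$ norm. Hence $|\nabla u|\le N^C$ on $Q_0$.

**Localization.** Let $A'$ be admissible, and $C^{1,1}$ in $\frac13\mathcal Q$. Let $Y$ be a diffusion started at $0$ whose generator equals $\nabla\cdot A'\nabla$ in $\frac13\mathcal Q$. Then
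$$\big|\mathbf E\varphi(Y_\tau)-e^{\tau\nabla\cdot A'\nabla}\varphi(0)\big|\le N^C\theta(1+\tau)^2\big(1+\mathbf E|Y_\tau|^4\big).\tag{3.5}$$
Indeed, the two diffusions have the same law until they leave $\frac13\mathcal Q$. By (3.1) and Kolmogorov's continuity estimate, they leave before time $\tau$ with probability at most $N^C\tau^2\theta^4$. Now apply Cauchy–Schwarz.

## 4. Two expansions

From now on $j_a$ and $\mathbf a_n$ denote the rescaled fields $j_a(R\,\cdot)$ and $\mathbf a_n(R\,\cdot)$. Write $f_a=\nabla\cdot j_a$, $B_a=B_{j_a}$ and $q(x)=|x|^2$. Fix $\alpha\in(0,\frac12)$ and set
$$\ell=N-8H,\quad m=N-5H,\quad\sigma=s_\ell,\quad\varepsilon=\sigma^{-1}\asymp N^{-1/2},\quad M=N^\alpha,\quad\Gamma_n=\sum_{\ell<a\le n}\gamma_a .$$

### 4.1 The good event

Let $A_n$ be the periodic extension of $(\mathbf a_n/s_n)|_{\mathcal Q}$, and take $A=A_\ell$. Let $\chi$ be a standard cutoff between $\frac13\mathcal Q$ and $\mathcal Q$. Put
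$$\hat j_a=\chi j_a\quad(\ell<a\le N+H),\qquad\hat j_a=\chi\,(j_a-j_a(0))\quad(a>N+H).$$
Let $\Omega_0$ be the event on which:

1. $|A|\le N^2$;
2. $\mathsf e(\cdot\,;A)\le M\varepsilon$ on $\mathcal D_{\ell-2H}$, and $\mathsf e(\cdot\,;A)\le N^{-10}$ on $\mathcal D_{\ell+H}$;
3. $\sum_{a>\ell}\big(\|\hat j_a\|_{L^\infty}+(r_a\wedge1)\|\nabla\hat j_a\|_{L^\infty}\big)\le M$.

Condition 1 fails with probability at most $Ce^{-N}$, by (J3). Condition 2 involves at most $e^{CH}$ distinct cubes, to which (I2) and (2.2) apply. In condition 3, each of the $9H$ shells with $a\le N+H$ involves at most $e^{CH}$ cubes of its own scale. The remaining terms are sub-Gaussian with geometrically decaying norms. Union bounds give
$$\mathbb P[\Omega_0^c]\le\exp(CH-cM^2/H^2)\le C\exp(-N^{\beta'})\qquad\text{for every }\beta'<2\alpha .\tag{4.1}$$
By (J2) and (J4), changing the signs of any shells above $\ell$ preserves $\mathbb P$. It also preserves $A$ and $\Omega_0$.

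On $\Omega_0$ we can apply Lemma 4 in two ways.

- **Fine estimate:** $i=\ell-H$ and $\mathsf e=M\varepsilon$, for arbitrary sums of the $\hat j_a$.
- **Coarse estimate:** $i=m-H$ and $\mathsf e=N^{-10}$, for sums of the $\hat j_a$ with $a>m$.

Let $h$ be a sum of $\hat j_a$'s, and let $u=(\lambda-\nabla\cdot(A+\varepsilon h)\nabla)^{-1}\varphi$. Since $HM\varepsilon\to0$, the fine estimate shows that $\sum_k\varepsilon^k(\mathcal GB_h)^k\mathcal G\varphi$ converges in the norm $[\cdot]+E(\cdot)$. By uniqueness its sum is $u$. With (3.4) we get, on $\Omega_0$ and for fixed $k_0$,
$$u(0)=\sum_{k<k_0}\varepsilon^k\mathcal M(\mathcal GB_h)^k\mathcal G\varphi+O\big((HM\varepsilon)^{k_0}/|\lambda|\big).\tag{4.2}$$

Call a random variable $Z$ *negligible* if $\|Z\|_p\le(pN)^C\theta$ for all $p\ge2$. Markov's inequality then gives $\mathbb P[|Z|>N^{-10}]\le e^{-N}$.

For $k\le4$, the number $W_k^0(0)$ is a multiple integral of $k$ drifts against the integrable, exponentially decaying kernels $G$ and $\nabla G$. Whether built from the $\hat j_a$ or from the $j_a$, these drifts have $L^p(\mathbb P)$ norm at most $C\sqrt p\,\theta^{-9}$ at each point. The two versions agree on $\frac13\mathcal Q$. Therefore
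$$\|W_k^0(0)\|_p\le Cp^2\theta^{-36},\quad\text{and replacing }\hat j_a\text{ by }j_a\text{ changes }W_k^0(0)\text{ negligibly.}\tag{4.3}$$

### 4.2 The quenched law

For large $t$, take $N=\lfloor\log_3(t^{1/2}(\log t)^{1/4})\rfloor$ and $R=\sqrt{\sigma t}$. Then $R\asymp3^N$ by (I1). Fix $\psi\in C_c^\infty(-1,1)$ equal to $1$ near $0$, and define
$$B=\sum_{a>\ell}B_a,\qquad u_k(\lambda)=(GB)^kG\varphi(0),\qquad\mathcal I[u]=\frac1{2\pi}\int_{\mathbb R}e^{1+\mathrm iy}\,\psi(y/N^K)\,u(1+\mathrm iy)\,dy .$$

**Proposition 5.** *For a suitable $K=K(d)$ and every test function $\varphi$,*
$$\mathbf E\varphi(X_t/R)=e^\Delta\varphi(0)+\varepsilon\,\mathcal I[u_1]+\varepsilon^2\,\mathcal I[u_2]+\mathcal R .$$
*There is a negligible $Z$ such that, on $\Omega_0$,*
$$|\mathcal R|\le H^C(M\varepsilon)^3+Z,\qquad|\mathcal I[u_k]|\le H^CM^k+Z\quad(k=1,2).\tag{4.4}$$
*For all $p<\infty$ and $\delta>0$, we have $\|\mathcal R\|_p\le CN^{-3/2+\delta}$ and $\|\mathcal I[u_2]\|_p\le CN^\delta$.*

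*Proof.* Work on $\Omega_0$. Let $h=\sum_{a>\ell}\hat j_a$ and $P(\tau)=e^{\tau\nabla\cdot(A+\varepsilon h)\nabla}\varphi(0)$.

*Step 1: reduction to the resolvent.* In $\frac13\mathcal Q$, the process $X_{t\tau}/R$ has generator $\nabla\cdot(A+\varepsilon h)\nabla$. By (3.5) and (I4), $\mathbf E\varphi(X_t/R)$ differs negligibly from $P(1)$.

The function $F(\tau)=e^{-\tau}P(\tau)1_{\tau\ge0}$ has Fourier transform $y\mapsto u(0)|_{\lambda=1+\mathrm iy}$. So $\mathcal I[u(0)]$ is the value at $1$ of a mollification of $eF$ at scale $N^{-K}$. By (3.1) and the Markov property, $|F(\tau)-F(1)|\le N^{C_1}|\tau-1|^{1/2}$ on $\mathbb R$, with $C_1=C_1(d)$. Take $K=2C_1+20$. Then $P(1)=\mathcal I[u(0)]+O(N^{-10})$. In the same way, $e^\Delta\varphi(0)=\mathcal I[u_0]+O(N^{-10})$.

*Step 2: replacing $\mathcal G$ by $G$.* Use (4.2) with $k_0=3$. For $k=0$, the coarse estimate bounds the cost of the replacement by $N^{-9}/|\lambda|$. For $k=2$, the fine estimate bounds it by $H^C(M\varepsilon)^3/|\lambda|$.

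For $k=1$, write $h=h'+h''$ with $h'=\sum_{\ell<a\le m}\hat j_a$. The coarse estimate handles $h''$. We claim that the contribution of $h'$ is negligible. Put $v=\mathcal G\varphi$ and $w=(\lambda-\nabla\cdot A^{\mathsf T}\nabla)^{-1}(1_{Q_0}/|Q_0|)$. Then
$$\mathcal M\mathcal GB_{h'}\mathcal G\varphi=-\int\nabla w\cdot h'\nabla v .$$
Condition on a realization of $\mathbf a_\ell$ satisfying conditions 1 and 2. Then $v$ and $w$ are deterministic, while $h'$ is centered and has range $Cr_m\le C\theta^5$. The energy estimate gives $\|\nabla w\|_{L^2}^2\le N^C\theta^{-d}$. Lemma 4 gives $\int_Q|\nabla v|^2\le N^C\theta^{5d-4}$ for each $Q\in\mathcal D_m$ inside $\mathcal Q$. Summing over these cubes,
$$\sum_Q\Big(\int_Q|\nabla w||\nabla v|\Big)^2\le N^C\theta^{4d-4}.$$
The claim follows from (2.1). The same argument applies with $G$ in place of $\mathcal G$.

*Step 3: conclusion.* By (3.4) and (4.3), up to a negligible error,
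$$u(0)=u_0+\varepsilon u_1+\varepsilon^2u_2+O\big(H^C(M\varepsilon)^3/|\lambda|\big).$$
Apply $\mathcal I$. Negligible errors remain negligible by Minkowski's inequality, and $\int_{|y|\le N^K}|1+\mathrm iy|^{-1}dy\le H$. This proves the first bound in (4.4). The second follows in the same way from the bound on $[W_k^0]$.

For the moment bounds, note that $\mathcal R$ and $u_2$ do not depend on $\alpha$, so we may take $\alpha$ small. Off $\Omega_0$, use (I4), (4.1), (4.3) and Hölder's inequality. ∎

### 4.3 The effective diffusivities

Let $h$ be a finite sum of shells, without cutoff. For $k\ge1$,
$$\mathbb E\big[(GB_h)^kGq(0)\big]=2\lambda^{-2}\operatorname{tr}\mathbb E\big[h(Th)^{k-1}\big].\tag{4.5}$$
Indeed, $(GB_h)^kGq=2\lambda^{-1}G\nabla\cdot\big(h(Th)^{k-1}x\big)$. The commutator of $T$ with $x_i$ is convolution with an integrable kernel. Hence $h(Th)^{k-1}x$ equals $\sum_ix_i\,h(Th)^{k-1}e_i$ plus a stationary field. Taking the expectation and then the divergence gives (4.5).

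By (J1) and (J3), the spectral measure of $j_a$ has mass at most $C$, density at most $Cr_a^d$, and second moment at most $Cr_a^{-2}$. Define
$$\gamma_a(\lambda)=\frac1d\operatorname{tr}\mathbb E[j_aTj_a]=\int\frac{|\xi|^2}{\lambda+|\xi|^2}\,\pi_a(d\xi).$$
Here $\pi_a$ is the spectral measure of $\nabla\Delta^{-1}\nabla\cdot(j_ae_1)$. It has mass $\gamma_a$ and obeys the same three bounds. For $\operatorname{Re}\lambda>0$ it follows that
$$|\gamma_a(\lambda)-\gamma_a|\le C|\lambda|^{1/2}r_a,\qquad|\gamma_a(\lambda)|\le C\min\{1,|\lambda|^{-1}r_a^{-2}\}.\tag{4.6}$$
For the first bound, split the integral at $|\xi|^2=|\lambda|^{1/2}/r_a$.

Now let $n$ be large, and take $N=n+4\lceil\log^3n\rceil$ and $R=3^N$. Then $m<n$ and $n+1\le N-3H$. With $\lambda=1$, put
$$h_L=\sum_{\ell<a\le L}j_a,\qquad\Theta_L=\frac1d\operatorname{tr}\mathbb E\big[h_L(Th_L)^3\big].$$

**Proposition 6.** *For every $\delta>0$,*
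$$s_{n+1}-s_n=\frac{\gamma_{n+1}}\sigma+\frac{\Theta_{n+1}-\Theta_n}{\sigma^3}+O(n^{-2+\delta}).$$

*Proof.* For $L\in\{n,n+1\}$, let $u^L=(1-\nabla\cdot(A+\varepsilon\chi h_L)\nabla)^{-1}q$. We compute $\mathbb E[1_{\Omega_0}(u^{n+1}(0)-u^n(0))]$ in two ways.

First, $A+\varepsilon\chi h_L=\lambda_L^{-1}A_L$ on $\frac13\mathcal Q$, where $\lambda_L=\sigma/s_L\to1$. By (2.2) and (J3), outside an event of probability $e^{-N/3}$ we have $|A_L|\le N^2$ and $\mathsf e(\cdot\,;A_L)\le N^{-10}$ on $\mathcal D_{N-2H}$. Apply (3.5), then Lemma 4 for $A_L$ with $i=N-H$ and $k=0$, and then (3.4). On $\Omega_0$ and outside this event,
$$u^L(0)=\lambda_L(\lambda_L-\Delta)^{-1}q(0)+O(N^{-9})=2d\,s_L/\sigma+O(N^{-9}).$$
By (4.2), $|u^L(0)|\le C$ on $\Omega_0$. So the expectation equals $2d(s_{n+1}-s_n)/\sigma+O(N^{-9})$.

Second, use (4.2) with $k_0=5$.

- The terms with $k=0$ cancel.
- The terms with $k=1,3$ have expectation zero, as we see by changing the signs of all shells above $\ell$.
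- For $k=2$, change the sign of $j_{n+1}$ alone. Only the term with two factors $\hat j_{n+1}$ survives in the difference. By the coarse estimate, replacing $\mathcal G$ by $G$ in it costs $O(N^{-9})$.
- For $k=4$, by the fine estimate, replacing $\mathcal G$ by $G$ costs at most $H^C(M\varepsilon)^5$.

Remove $\mathcal M$, $\chi$ and $1_{\Omega_0}$ using (3.4), (4.3) and (4.1). By (4.5), the expectation equals
$$2d\big(\varepsilon^2\gamma_{n+1}(1)+\varepsilon^4(\Theta_{n+1}-\Theta_n)\big)+O\big(H^C(M\varepsilon)^5\big).$$
Compare the two results, use (4.6), and take $\alpha$ small. ∎

## 5. Bounds on the coefficients

**Lemma 7.** *Let $|\lambda|=1$ and $\operatorname{Re}\lambda>0$. Let $j$ be a shell rescaled to length $r$, and let $F=T(jU)$, where $U=e_1$ or $U(x)=2x$. Then $\|F(x)\|_p\le C\langle x\rangle$. If $r\le S\le1$, then*
$$jF-\mathbb E[jF]=Z_1+Z_2,\qquad\|Z_1(x)\|_p\le C\langle x\rangle,\qquad\|Z_2(x)\|_p\le C\langle x\rangle\,r/S,$$
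*where $Z_1$ is centered and has range $CS$. If $U=e_1$, then $Z_1$ and $Z_2$ are stationary.*

*Proof.* We have $F=\nabla G*\big((\nabla\cdot j)\cdot U\big)$, which settles the case $r\ge1$. For $r\le S\le1$, cut off the kernel $\nabla G$ smoothly at radius $S$. This splits $F$ into a near part $F_S$ and a far part $F-F_S$.

The near kernel has $L^1$ norm at most $CS$, so $\|F_r(x)\|_p\le C\langle x\rangle$. In the far part, move the divergence onto the kernel. The resulting kernel, weighted by $\langle\cdot\rangle$, has $L^2$ norm at most $CS^{-d/2}$. So (2.1) gives
$$\|(F-F_S)(x)\|_p\le C\langle x\rangle(r/S)^{d/2}.$$
The case $S=r$ bounds $F$, and hence every $F_S$. Take $Z_1=jF_S-\mathbb E[jF_S]$. ∎

**Lemma 8.** *In the setting of §4.2, for every $\lambda$ with $\operatorname{Re}\lambda=1$, we have $\|u_1(\lambda)\|_p\le C|\lambda|^{-3/2}$. If $\varphi=q$, then $u_1=0$ and*
$$\|u_2(\lambda)-2d\lambda^{-2}\Gamma_N\|_p\le C|\lambda|^{-2}\log(2|\lambda|).$$

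*Proof.* We use the two formulas
$$GB_av(0)=\int\nabla G(-y)\cdot j_a(y)\nabla v(y)\,dy=\int G(y)\,f_a(y)\cdot\nabla v(y)\,dy.\tag{5.1}$$
For $v=G\varphi$ we have $|\nabla v|\le C|\lambda|^{-1}\langle y\rangle^2$. Apply (2.1) to the first formula and Minkowski's inequality to the second. With $r_a'=|\lambda|^{1/2}r_a$, this gives
$$\|GB_aG\varphi(0)\|_p\le C|\lambda|^{-3/2}\min\{(r'_a)^{1/2},1/r'_a\}.$$
Summing over $a$ proves the first claim.

Now let $\varphi=q$. Then $GB_aGq(0)=2\lambda^{-1}\int G(y)\,y\cdot f_a(y)\,dy$. This vanishes, because $G$ is radial and $f_a$ has zero flux through spheres.

By scaling, $u_2=\lambda^{-1}|\lambda|^{-1}\sum_{a,b>\ell}U_{ab}$, where $U_{ab}=GB_av_b(0)$ and $v_b=GB_bq$. These are computed with spectral parameter $\lambda/|\lambda|$ and shell lengths $r'_a$. The argument just given and Lemma 7 yield
$$\|v_b(x)\|_p\le C\langle x\rangle\varpi_b,\qquad\|\nabla v_b(x)\|_p\le C\langle x\rangle,\qquad\varpi_b:=\min\{(r'_b)^{1/2},1/r'_b\}.$$
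Since $B_av_b=\nabla\cdot(f_av_b)$, we always have $\|U_{ab}\|_p\le C\varpi_b/r'_a$.

If $a\ne b$, then $U_{ab}$ is centered, and (2.1) applied to (5.1) gives $\|U_{ab}\|_p\le C(r'_a)^{1/2}$. Interpolating between the two bounds,
$$\|U_{ab}\|_p\le C\min\{(r'_a)^{1/8},1/r'_a\}\,\varpi_b^{1/4}.$$
If $a=b$ and $r'_a\ge1$, then $\|U_{aa}\|_p\le C(r'_a)^{-2}$. If $a=b$ and $r'_a\le1$, use Lemma 7 with $S=(r'_a)^{1/2}$, together with (2.1):
$$\|U_{aa}-\mathbb EU_{aa}\|_p\le C(S^{1/2}+r'_a/S)\le C(r'_a)^{1/4}.$$
These bounds are summable, so $\|u_2-\mathbb Eu_2\|_p\le C|\lambda|^{-2}$.

Finally, $\mathbb Eu_2=2d\lambda^{-2}\sum_{a>\ell}\gamma_a(\lambda)$ by (4.5). By (4.6), this sum is $\Gamma_N+O(\log(2|\lambda|))$. ∎

**Lemma 9.** *In the setting of Proposition 6, the quantity $\omega_n:=\Theta_{n+1}-\Theta_n+\gamma_{n+1}\Gamma_n$ is bounded.*

*Proof.* On stationary square-integrable fields, $\mathcal T=-T$ is the multiplier $\xi\otimes\xi/\langle\xi\rangle^2$. Put $(y,z)=\mathbb E[y\cdot\mathcal Tz]$ and $|z|_{\mathcal T}^2=(z,z)$. This seminorm is at most $\|z\|_2$, and it depends only on $\nabla\cdot z$.

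Let $F_b=\mathcal Tj_be_1$ and $z_{ab}=j_aF_b$. Antisymmetry and (J4) give $\Theta_L=-\big|\sum_{\ell<a,b\le L}z_{ab}\big|_{\mathcal T}^2$. Terms in which some shell occurs an odd number of times vanish. Thus, with $b=n+1$,
$$\Theta_n-\Theta_{n+1}=|z_{bb}|_{\mathcal T}^2+\sum_{\ell<a\le n}\Big(2(z_{aa},z_{bb})+|z_{ab}+z_{ba}|_{\mathcal T}^2\Big).\tag{5.2}$$
By Lemma 7, all the $z$'s are bounded in $L^2$. Its proof also applies to $r_b\partial_ij_b$, and so $\|\nabla z_{bb}\|_2\le C/r_b$.

Fix $a\le n$. Put $S=\sqrt{r_ar_b}$ and $\tau=r_a/S=S/r_b$. Let $\Pi$ be the projection onto frequencies $|\xi|\le1/S$.

*The term $(z_{aa},z_{bb})$.* Apply Lemma 7 at radius $\sqrt{r_aS}$. The field $Z_1$ has spectral density at most $C(r_aS)^{d/2}$. Hence $\|\Pi(z_{aa}-\mathbb Ez_{aa})\|_2\le C\tau^{1/2}$. Also $\|(1-\Pi)z_{bb}\|_2\le S\|\nabla z_{bb}\|_2\le C\tau$. Since $\mathcal T$ kills constants, $|(z_{aa},z_{bb})|\le C\tau^{1/2}$.

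*The term $z_{ba}$.* We have $\|\Pi F_a\|_2\le C\tau$. Also $(1-\Pi)F_a=\nabla\phi$, with $\phi$ stationary and $\|\phi\|_2\le CS$. Both fields are independent of $j_b$, and $\nabla\cdot(j_b\nabla\phi)=\nabla\cdot(f_b\phi)$. Hence $|z_{ba}|_{\mathcal T}\le C\tau$.

*The term $z_{ab}$.* By independence, $|z_{ab}|_{\mathcal T}^2$ is the integral of $\mathcal T(\xi+\zeta)$ against the spectral measures of $j_a$ (in $\xi$) and of $F_b$ (in $\zeta$). We have $|\mathcal T(\xi+\zeta)-\mathcal T(\xi)|\le C\min\{1,|\zeta|/|\xi|\}$. Splitting at $|\xi|=1/S$, we see that replacing $\mathcal T(\xi+\zeta)$ by $\mathcal T(\xi)$ costs $C\tau$. By (J4), $(j_ae_i,j_ae_k)=\gamma_a(1)\delta_{ik}$. Using (4.6),
$$|z_{ab}|_{\mathcal T}^2=\gamma_a(1)\|F_b\|_2^2+O(\tau)=\gamma_a\gamma_b+O(\tau+r_b).$$

Insert the three estimates into (5.2). The errors have a bounded sum, because $\tau=3^{-(b-a)/2}$ and $Hr_b\le1$. ∎

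## 6. Proof of Theorem 1

**Part (d).** Proposition 6 and Lemma 9 give
$$s_{n+1}-s_n=\frac{\gamma_{n+1}}\sigma+\frac{\omega_n-\gamma_{n+1}\Gamma_n}{\sigma^3}+O(n^{-2+\delta}).\tag{6.1}$$
In particular $s_{n+1}-s_n=O(n^{-1/2})$. So the values of $\sigma$ attached to the indices $n'\in[\ell,n]$ differ from each other by $O(Hn^{-1/2})$. Summing (6.1) over these indices gives
$$s_n+s_{n+1}=2\sigma+\frac{2\Gamma_n+\gamma_{n+1}}\sigma+O(H^2n^{-3/2}).$$
Multiply this by (6.1). The terms in $\Gamma_n/\sigma^2$ cancel, leaving
$$s_{n+1}^2-s_n^2=2\gamma_{n+1}+\frac{\gamma_{n+1}^2+2\omega_n}{\sigma^2}+O(n^{-3/2+\delta}).\tag{6.2}$$
Since $\sigma^2\asymp n$, summation and (J5) prove (d).

For the other parts we may assume that $t$ is large, by (I4). We use the setting of §4.2, in which $N\asymp\log t$.

**Part (a).** We have $D_t=\sigma\,\mathbf Eq(X_t/R)$. Proposition 5 and Lemma 8 give
$$D_t=2d\sigma+\sigma^{-1}\mathcal I[u_2]+O_{L^p}(N^{-1+\delta}).\tag{6.3}$$
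Since $\mathcal I[\lambda^{-2}]=1+O(N^{-K})$, Lemma 8 also gives $\mathcal I[u_2]=2d\Gamma_N+O_{L^p}(1)$. So $D_t$ is within $O_{L^p}(N^{-1/2})$ of the deterministic number $2d(\sigma+\Gamma_N/\sigma)$. By (d) and (J5),
$$(\sigma+\Gamma_N/\sigma)^2=2c_*N\log3+O(\log N)=c_*\log t+O(\log\log t).$$
This proves both bounds on $D_t$.

For any test function, Proposition 5 and Lemma 8 give
$$\|\mathbf E\varphi(X_t/R)-e^\Delta\varphi(0)\|_p\le C\varepsilon.\tag{6.4}$$
Take $\varphi=x_i$ and use $t^{-1}|\mathbf EX_t|^2=\sigma|\mathbf EX_t/R|^2$. This completes (a).

**Part (b).** Choose $\beta<\beta'<2\alpha<\delta$. Apply (4.4) to $\varphi=q$, for which $u_1=0$, and to $\varphi=x_i$. On $\Omega_0$, outside an event of probability $Ce^{-N}$,
$$|D_t-2d\sigma|+t^{-1}|\mathbf EX_t|^2\le H^CN^{2\alpha-1/2}.$$
By (d), $\sigma=\sqrt{c_*\log t}+O(HN^{-1/2})$. Now use (4.1).

**Part (c).** Apply (6.4) to $x\mapsto\varphi(\varsigma x/\sqrt2)$, where $\varsigma^2=\sigma/\sqrt{c_*\log t}=1+O(H/N)$. ∎

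## 7. Proof of Theorem 2

The shells constructed in [ABK, Appendix A] satisfy (J1)–(J5) after $\nu$ and the $j_n$ are divided by a constant. This is a linear time change. It preserves the statement of Theorem 2 up to the values of the additive constants, so we ignore it.

The entries of each shell above the diagonal are i.i.d. Gaussian fields. Taking the Fourier transform of that construction shows that, for large $a$, each entry of the rescaled shell has spectral measure
$$\mu_a(d\xi)=|\hat\eta(\xi/R)|^2\,w(r_a|\xi|)\,\mathfrak m(d\xi).$$
Here $w(r)=\int_r^{3r}u^{d-1}|\hat\phi(u)|^2du$ for a radial $\phi\in C_c^\infty$, and
$$\sum_{a\in\mathbb Z}w(3^ar)=1,\qquad0\le w(r)\le C\min\{r^2,r^{-2}\}.$$
Dropping the factor $|\hat\eta|^2$ changes $\mu_a$ by $O(3^{-a})$ in total variation. In particular $\gamma_a=\frac{d-1}d\mu_a(\mathbb R^d)=c_*\log3+O(3^{-a})$.

### 7.1 The logarithmic term in $s_n^2$

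If $\Xi$ is antisymmetric with i.i.d. standard Gaussian entries above the diagonal, then
$$E[(x\cdot\Xi y)(x'\cdot\Xi y')]=(x\cdot x')(y\cdot y')-(x\cdot y')(y\cdot x').$$
Apply Wick's theorem to the four factors $h_L$ in $\Theta_L$. The pairing (12)(34) vanishes, because $T$ kills constants. Let $\mu=\sum_{\ell<a\le L}\mu_a$, and let $\vartheta$ be the angle between $\xi$ and $\zeta$. The pairings (13)(24) and (14)(23) give, in that order, the two terms of
$$\Theta_L=\frac1d\iint\frac{|\xi|^2|\zeta|^2\sin^2\vartheta}{\langle\xi\rangle^2\langle\xi+\zeta\rangle^2}\Big(\frac{\xi\cdot\zeta}{\langle\zeta\rangle^2}-\frac{(d-1)|\xi|^2}{\langle\xi\rangle^2}\Big)\mu(d\xi)\,\mu(d\zeta).$$

Replace each $\langle\cdot\rangle$ by $|\cdot|$. Both new integrands are bounded, because $|\xi+\zeta|\ge\max\{|\xi|,|\zeta|\}\sin\vartheta$. As in (4.6), $\sup_\zeta\int\langle\xi+\zeta\rangle^{-2}\mu_a(d\xi)\le Cr_a$. So the replacement costs $O(H\theta)$.

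Now symmetrize the second term in $\xi$ and $\zeta$. Use $|\xi|^2+|\zeta|^2=|\xi+\zeta|^2-2\xi\cdot\zeta$, and the fact that $\sin^2\vartheta$ has spherical mean $\frac{d-1}d$. This gives
$$\Theta_L=-\frac12\Gamma_L^2+\iint\Lambda\,d\mu\,d\mu+O(H\theta),\qquad\Lambda(\xi,\zeta)=\frac{\xi\cdot\zeta\,\sin^2\vartheta}{|\xi+\zeta|^2}.$$

The kernel $\Lambda$ is symmetric and scale invariant, and $|\Lambda|\le\min\{|\xi|/|\zeta|,|\zeta|/|\xi|\}$. Therefore
$$\iint\Lambda\,d\mu_a\,d\mu_b=I_{a-b}+O(3^{-\ell}),$$
where $I_{a-b}$ is the same integral without the factors $|\hat\eta|^2$. The sequence $I_k$ is even, and $|I_k|\le C3^{-|k|}$. It follows that
$$\omega_n=-\tfrac12\gamma_{n+1}^2+\sum_{k\in\mathbb Z}I_k+O(H\theta).$$

We compute the sum using $\sum_aw(3^ar)=1$ and $\int_0^\infty(1+2r\cos\vartheta+r^2)^{-1}dr=\vartheta/\sin\vartheta$. An integration by parts then gives
$$\sum_kI_k=g_d^2\log3\;\frac{\int_0^\pi\vartheta\cos\vartheta\,\sin^{d-1}\vartheta\,d\vartheta}{\int_0^\pi\sin^{d-2}\vartheta\,d\vartheta}=-\frac{d-1}{d^2}\,g_d^2\log3=-\frac{c_*^2\log3}{d-1}.$$
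Since $\sigma^2=2c_*n\log3+O(H)$, the recurrence (6.2) becomes
$$s_{n+1}^2-s_n^2=2c_*\log3-\frac{c_*}{(d-1)\,n}+O(n^{-3/2+\delta}).$$
Summing proves (1.2).

### 7.2 The limit laws

Return to the setting of §4.2, and put $\tilde f=\sum_{a>\ell}f_a$. The entries of its stream matrix have spectral measure $\varrho_t\,\mathfrak m$, where
$$\varrho_t(\xi)=|\hat\eta(\xi/R)|^2\,\bar w(r_\ell|\xi|),\qquad\bar w(r)=\sum_{k\ge1}w(3^kr).$$
We have $0\le\varrho_t\le1$, and $\varrho_t(\xi)\to1$ for $\xi\neq0$. Also $\bar w(r)=1-O(r^2)$ as $r\to0$, and $\bar w(r)=O(r^{-2})$ as $r\to\infty$.

Let $Y_k$ be the inverse Laplace transform of $u_k$ at time $1$. It is the $k$-th term in the Duhamel series of $e^{\Delta+B}\varphi(0)$. In the two cases below, Lemma 8 and Fourier inversion give $\|\mathcal I[u_k]-Y_k\|_2\to0$.

**The first moment.** For $\varphi(x)=x$ we have $Y_1=\int_0^1e^{\tau\Delta}\tilde f(0)\,d\tau$. This is a centered Gaussian vector. Its covariance is the identity times
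$$\frac{d-1}d\int\frac{(1-e^{-|\xi|^2})^2}{|\xi|^2}\,\varrho_t\,d\mathfrak m\ \longrightarrow\ c_*\int_0^\infty\frac{(1-e^{-r^2})^2}{r^3}\,dr=c_*\log2 .$$
By Proposition 5, $\mathbf EX_t=\sqrt{t/\sigma}\,(Y_1+o_{L^2}(1))$. Since $\sigma\sim\sqrt{c_*\log t}$, the limit law for $\mathbf EX_t$ follows.

**The second moment.** Take $\varphi=q$. We use $Bq=2x\cdot\tilde f$ and the identity
$$e^{\tau\Delta}(x\cdot F)=x\cdot e^{\tau\Delta}F+2\tau\,e^{\tau\Delta}\nabla\cdot F .$$
With $v=e^{\tau'\Delta}\tilde f$, these give
$$Y_2=2\iint_{\tau,\tau'>0,\ \tau+\tau'<1}e^{\tau\Delta}\Big[\tilde f\cdot v+2\tau\,\nabla\cdot\big((\tilde f\cdot\nabla)v\big)\Big](0)\,d\tau\,d\tau' .$$
The second summand has mean zero by stationarity. Put $\Psi(r)=1-(1-e^{-r^2})/r^2$. Then, for a constant $C_2$,
$$\mathbb EY_2=2(d-1)\int\Psi(|\xi|)\,\varrho_t\,d\mathfrak m=2dc_*\log(1/r_\ell)+C_2+o(1).$$

Represent the stream matrix spectrally, using a fixed Gaussian noise with control measure $\mathfrak m$. Then $Y_2-\mathbb EY_2$ has the law of a double Wiener–Itô integral with kernel $\mathsf k(\xi,\zeta)\sqrt{\varrho_t(\xi)\varrho_t(\zeta)}$. The symmetrized matrix kernel $\mathsf k$ is continuous and does not depend on $t$.

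By Lemma 8 the variance of $Y_2$ is bounded. Fatou's lemma therefore gives $\mathsf k\in L^2(\mathfrak m\otimes\mathfrak m)$. By dominated convergence, $Y_2-\mathbb EY_2$ converges in law to the double integral of $\mathsf k$. This limit is nonzero, because $\mathsf k$ is continuous and $\operatorname{tr}\mathsf k(\xi,-\xi)=2(d-1)\Psi(|\xi|)>0$ for $\xi\ne0$.

By (6.3),
$$D_t=2d\,\Sigma_t+\frac{Y_2-\mathbb EY_2+o_{L^2}(1)}\sigma,\qquad\Sigma_t:=\sigma+\frac{\mathbb EY_2}{2d\sigma}.$$
Now use (1.2), $r_\ell=3^\ell/R$ and $R^2=\sigma t$. For constants $C_3$ and $C_4$,
$$\begin{aligned}\Sigma_t^2&=2c_*\log R-\frac{c_*}{d-1}\log\ell+C_3+o(1)\\&=c_*\Big(\log t+\Big(\frac12-\frac1{d-1}\Big)\log\log t\Big)+C_4+o(1).\end{aligned}$$
Expanding the square root gives the limit law for $D_t$, since $d\big(\frac12-\frac1{d-1}\big)=\frac{d(d-3)}{2(d-1)}$. ∎
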